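\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cH}{\mathcal{H}}

\title{Sum-of-Squares Lower Bounds for Independent Set\\
in Ultra-Sparse Random Graphs via Tree Cumulants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of the theorem of Kothari, Potechin and Xu that, with high
probability, the degree-$2D$ Sum-of-Squares relaxation of independent set on
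$G(n,d/n)$ has value $\Omega(n/(\sqrt d\,D^4))$. The proof also removes the
factor $D^4$: for all fixed $d$ and $D$ the value is $\Omega(n/\sqrt d)$, with
an absolute implied constant.

The bound follows from a deterministic statement about bounded-degree graphs of
large girth whose least eigenvalue is not too negative. We build the
pseudo-expectation from the cumulants of a Markov chain on a tree and derive its
positivity from that of the chain. No graph matrices, trace method or recursive
factorization are used. The only random matrix input is the standard spectral
bound for the adjacency matrix after high-degree vertices are removed.
\end{abstract}

\section{Introduction}

For a large constant $d$, the independence number of $G\sim G(n,d/n)$ is about
$2n\log d/d$~\cite{Fri90}. The Lov\'asz theta function certifies only an upper
bound of order $n/\sqrt d$~\cite{Coj05}. It is natural to ask whether the
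Sum-of-Squares (SoS) hierarchy, whose first level is the theta function, does
better at some higher constant degree. Kothari, Potechin and Xu~\cite{KPX24}
proved that degree $2D$ gains at most a factor $O(D^4)$.

\paragraph{Pseudo-calibration and graph matrices.}
Their proof, the only one we know of, belongs to the line of work that began
with planted clique~\cite{BHKKMP19} and reached polylogarithmic average degree
in~\cite{JPRTX21}. A candidate moment matrix is expanded in graph matrices and
factored approximately, and the errors are controlled by norm bounds. When $d$
is constant, no logarithmic loss in these bounds is affordable. Most
of~\cite{KPX24} is a delicate trace computation that avoids such losses.

\paragraph{Sparsity as a resource.}
At degree $2$ there is an easier route. A sparse random graph looks locally like
a tree, and one can imitate the correlations of a Markov chain on that
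tree~\cite{BKM19,BMR21}. Degree-$2$ solutions have been lifted to degree $4$
in~\cite{MRX20}. Kunisky~\cite{Kun20} lifts incoherent degree-$2$ solutions over
the hypercube to higher degree, by summing over forests whose edges carry the
degree-$2$ matrix. Among earlier constructions, that one is closest to ours.

\paragraph{This work: comparison with a true distribution.}
We carry the tree approach to every constant degree. A tree has a true
distribution on independent sets with the density we want. We copy the formula
for its cumulants to the graph, and show that the resulting moment matrix is
close in norm, on the sets that matter, to an explicit Gram matrix. Since the
girth can be taken as large as we like, every norm bound may lose an arbitrary
factor depending on $d$ and $D$. This is why crude estimates suffice.

\subsection{Our results}

\begin{definition}[Pseudo-expectation]
A \emph{degree-$2D$ pseudo-expectation} in the variables $(x_v)_{v\in V}$ is a
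linear functional $\pE$ on real polynomials of degree at most $2D$ such that
$\pE[1]=1$ and $\pE[f^2]\ge0$ whenever $\deg f\le D$.
\end{definition}

\begin{definition}[Independent set axioms]
We say that $\pE$ satisfies the \emph{independent set axioms} of a graph on $V$
if $\pE[(x_v^2-x_v)f]=0$ for each vertex $v$ and $\pE[x_ux_vf]=0$ for each edge
$uv$, whenever $\deg f\le 2D-2$.
\end{definition}

\begin{theorem}[Main result]\label{thm:main}
There is an absolute constant $c>0$ such that for all fixed $d,D\in\N$, with
probability $1-o_n(1)$, the graph $G\sim G(n,d/n)$ has a degree-$2D$
pseudo-expectation satisfying the independent set axioms with
\[
\sum_{v}\pE[x_v]\ \ge\ \frac{n}{c\sqrt d}\,.
\]
\end{theorem}

\begin{remark}
Theorem~\ref{thm:main} contains the main theorem of~\cite{KPX24}, whose bound is
$(1-o(1))\,n/(c\sqrt d\,D^4)$. It even gives that bound for all $D$
simultaneously. Only finitely many $D$ satisfy $D^4<\sqrt d$. For the others,
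Tur\'an's theorem gives with high probability a true independent set of size
$n/(d+2)\ge n/(3\sqrt d\,D^4)$. Removing the dependence on $D$ is left open in
\cite{KPX24}. We do not recover the graph matrix norm bounds of that paper, and
we do not track how large $n$ must be in terms of $d$ and $D$.
\end{remark}

Randomness is used only to verify the hypotheses of the following theorem.

\begin{theorem}[Graphs of large girth]\label{thm:det}
For all $\Delta,D\in\N$ and $\lambda\ge1$ there is a number $g$ with the
following property. Let $G$ have maximum degree at most $\Delta$, girth greater
than $g$, and adjacency matrix $A\succeq-\lambda I$. Then $G$ has a degree-$2D$
pseudo-expectation satisfying the independent set axioms with
$\pE[x_v]=1/(4\lambda+4)$ for every $v$.
\end{theorem}

\paragraph{Sources of the ideas.}
The trimming step is as in~\cite{FO05,KPX24}. Our cumulants are those of the
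Bethe approximation~\cite{YFW05}, computed by linear response~\cite{WT04}, and
the matrix $J$ below is a Bethe Hessian~\cite{SKZ14}. Working with connected
quantities is in the spirit of the connected truncation of~\cite{JPRTX21}.
Lemma~\ref{lem:tensor} is a variant of the bounds of Mingo and
Speicher~\cite{MS12}. Wick polynomials and their product formula are classical
(see~\cite{LM16}). The decomposition over subtrees is of Efron--Stein
type~\cite{ES81}; see~\cite{HM24} for related analysis of polynomials of Markov
chains on trees. Passing from Taylor coefficients at zero to a distant parameter
is familiar from Barvinok's method~\cite{Bar16}, and splitting a configuration
into distant clusters comes from many-body spectral theory~\cite{Sim77}. Apart
from textbook facts, the only result we use without proof is
Fact~\ref{fact:llv}.

\paragraph{Organization.}
Section~\ref{sec:overview} is an informal overview. Section~\ref{sec:norms}
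proves the one norm inequality we need. Section~\ref{sec:construction} reduces
Theorem~\ref{thm:main} to Theorem~\ref{thm:det} and defines $\pE$.
Section~\ref{sec:psd} proves positivity.

\subsection{Proof plan}

The functional $\pE$ depends on a density parameter $p$ and satisfies the axioms
by definition. Let $M$ be its moment matrix in the basis of Wick polynomials. We
prove two things. First, $\|M\|$ is bounded independently of the size of $G$,
even for complex $p$. Second, $M$ is close to a Gram matrix on sets that split
into small, mutually distant clusters. The first fact and the pigeonhole
principle allow us to discard all other sets.

\section{Overview of the argument}\label{sec:overview}

\paragraph{Warm-up: degree two.}
On a tree, consider the stationary Markov chain $y$ with $\E y_v=p$ that never
places two ones next to each other. Its covariance matrix is $pJ^{-1}$, where
$J\approx I+pA$ is an explicit matrix supported on the diagonal and the edges.
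The formula for $J$ makes sense on any graph, and $J\succ0$ when $p$ is at most
about $1/\lambda$. If the girth is large, then $C=pJ^{-1}$ has nearly the right
entries on the diagonal and the edges. To make room for correcting them, keep
each chosen vertex with probability $1/2$. This replaces $C$ by $(C+pI)/4$,
which stays positive after the correction.

\paragraph{Higher degree.}
Higher cumulants are obtained by differentiating $J^{-1}$, so they are built
from $J^{-1}$ and local tensors and have bounded norm. The Wick basis turns this
into a bound on $\|M\|$. A polynomial supported on one small cluster is a linear
function of $y$ plus a remainder. The linear parts interact through
$C\succeq0$. The remainders interact only when they overlap, and then they live
on a common tree, where positivity is automatic. Distant clusters behave
independently, which gives a tensor power of this picture.

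\paragraph{From entries to norms.}
Large girth makes the entries of $M$ close to those of the model just described,
but we need closeness in spectral norm. The two matrices are bounded holomorphic
functions of $p$, and their Taylor series at $0$ agree to high order. The
Schwarz lemma then gives the norm bound, with no estimate of individual error
terms.

\section{Norm bounds for tensors}\label{sec:norms}

Let $G$ be a graph on $V$ with maximum degree at most $\Delta$.

\begin{definition}[Flattening norm]
A \emph{tensor} is a complex array $X$ with one or more indices, each ranging
over $V$. Splitting the indices into two nonempty groups, rows and columns,
gives a matrix called a \emph{flattening}. Let $\|X\|_*$ be the largest spectral
norm of a flattening, or the largest modulus of an entry if $X$ has one index.
In both cases $\|X\|_*$ bounds every entry.
\end{definition}

\begin{lemma}\label{lem:tensor}
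Let $a,b,c$ be disjoint lists of indices with $b$ nonempty, and let $X(a,b)$ and
$Y(b,c)$ be tensors.
\begin{enumerate}
\item[(i)] The tensor $Z(a,b,c)=X(a,b)Y(b,c)$ satisfies
$\|Z\|_*\le\|X\|_*\|Y\|_*$.
\item[(ii)] If $b$ is a single index and $a,c$ are nonempty, the same bound
holds for $Z(a,c)=\sum_bX(a,b)Y(b,c)$.
\item[(iii)] Suppose a tensor has $k$ indices, has entries of modulus at most
$K$, and vanishes unless its indices are pairwise equal or adjacent. Then its
norm is at most $K(\Delta+1)^k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a flattening of $Z$; the case where $Z$ has one index is trivial. Subscripts
$1$ and $2$ denote the row and column parts of a list.

(i) If $X$ and $Y$ each have both row and column indices, the flattening is a
submatrix of the Kronecker product of a flattening of $X$ and one of $Y$.
Otherwise, by symmetry, all indices of $X$ are rows. Then $Y$ has both kinds of
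index, and for every vector $z$,
\[
\|Zz\|^2=\sum_{b,c_1}\Big(\sum_a|X(a,b)|^2\Big)\,|(Yz)(b,c_1)|^2
\le\|X\|_*^2\,\|Y\|_*^2\,\|z\|^2 .
\]

(ii) After exchanging $X$ and $Y$ if necessary, $a_1$ and $c_2$ are nonempty.
The flattening equals
$(X_{a_1|a_2b}\otimes I_{c_1})(I_{a_2}\otimes Y_{bc_1|c_2})$.

(iii) Each row and column of a flattening has at most $(\Delta+1)^k$ nonzero
entries.
\end{proof}

\section{Construction of the moment matrix}\label{sec:construction}

\subsection{Trimming the random graph}

We use the following special case of a theorem of Le, Levina and Vershynin,
which extends a result of Feige and Ofek~\cite{FO05}.

\begin{fact}[{\cite[Theorem 2.1]{LLV17}}]\label{fact:llv}
There is an absolute constant $C_0$ such that the adjacency matrix $A$ of
$G(n,d/n)$ has the following property with probability at least $1-1/n$. Choose
any set of at most $10n/d$ vertices and delete all edges incident to it. If the
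resulting graph has adjacency matrix $A'$ and maximum degree $d'$, then
$\|A'-\E A\|\le C_0(\sqrt d+\sqrt{d'})$.
\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:main} from Theorem~\ref{thm:det}]
Let $\Delta=4d$ and $\lambda=(3C_0+1)\sqrt d$, and take $g$ from
Theorem~\ref{thm:det}. The empirical degree distribution converges in
probability to $\mathrm{Poisson}(d)$, which exceeds $4d$ with probability at
most $1/(9d)$ by Chebyshev's inequality. So with high probability at most
$n/(8d)$ vertices have degree above $4d$. Delete them. Since $\E A\succeq-I$,
Fact~\ref{fact:llv} shows that the remaining graph has least eigenvalue at least
$-\lambda$.

Next delete a vertex from each cycle of length at most $g$. The expected number
of such cycles is bounded as $n\to\infty$, so with high probability at least
$n/2$ vertices survive. Passing to an induced subgraph cannot decrease the least
eigenvalue. Apply Theorem~\ref{thm:det} and substitute $x_v=0$ for each deleted
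vertex. The value is at least $n/(8\lambda+8)\ge n/(16\lambda)$.
\end{proof}

From now on $\Delta,\lambda,D$ are fixed, and $G$ has maximum degree at most
$\Delta$ and satisfies $A\succeq-\lambda I$. Induced subgraphs inherit both
properties. A \emph{constant} may depend on $\Delta,\lambda,D$ and on the number
of indices of the tensor at hand, but not on $G$. Write $d_v$ for the degree of
$v$ and $x_S=\prod_{v\in S}x_v$, and put
\[
p_0=\frac1{2\lambda+2}\le\frac14 .
\]

\subsection{The distribution on a forest}

Let $F$ be a forest and $m\in(0,1/2)^{V(F)}$. Root each component and sample
$y\in\{0,1\}^{V(F)}$ from the roots down. A root $v$ equals $1$ with probability
$m_v$. A child $v$ of $u$ equals $0$ if $y_u=1$, and otherwise equals $1$ with
probability $m_v/(1-m_u)$. Call this law $\mu_m$. It is supported on independent
sets, and $\E y_v=m_v$. In terms of its edge and vertex marginals,
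$\mu_m(y)=\prod_{uv}\mu_{uv}(y_u,y_v)\prod_v\mu_v(y_v)^{1-d_v}$. Hence, on
independent sets,
\begin{equation}\label{eq:h}
\mu_m(y)\ \propto\ e^{\langle h(m),y\rangle},\qquad
h_v(m)=\log\frac{m_v(1-m_v)^{d_v-1}}{\prod_{u\sim v}(1-m_u-m_v)} .
\end{equation}
In particular the choice of roots does not matter, and the restriction of
$\mu_m$ to a subtree is the law given by the same recipe on that subtree.

The \emph{forest process} with parameter $p\in(0,p_0]$ consists of
$y\sim\mu_{p\one}$, independent uniform signs $\xi_v\in\{\pm1\}$, and the
variables $x_v=y_v(1+\xi_v)/2$. The symbol $\E$ will always refer to this
process.

\subsection{Constructing the pseudo-expectation}

The formula for $h$ makes sense on $G$. Put $\Phi(w)=h(pw)-h(p\one)$. The
equation $\Phi(w)=t$ reads
\begin{equation}\label{eq:fixed}
w_v=e^{t_v}\Big(\frac{1-p}{1-pw_v}\Big)^{d_v-1}
\prod_{u\sim v}\frac{1-pw_u-pw_v}{1-2p}\,,
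\end{equation}
so $\Phi$ is also defined for complex $p$, including $p=0$. The Jacobian of
$\Phi$ is symmetric at every $w$, and at $w=\one$ it equals
\[
J=\frac1{1-p}\,I+\frac{p}{1-2p}\,A+\frac{p^2}{(1-p)(1-2p)}\,\mathrm{diag}(d_v).
\]
For $p\in[0,p_0]$ we have $p\lambda/(1-2p)\le1/2$, so $J\succeq I/2$. Also
$\|dJ/dp\|$ is at most a constant within distance $1/8$ of $[0,p_0]$. Hence
there is a constant $\delta\in(0,1/8]$ such that $\|J^{-1}\|\le4$ on the convex
domain
\[
\Omega=\{p\in\mathbb C:\ \mathrm{dist}(p,[0,p_0])<\delta\}.
\]
For $p\in\Omega$, the equation $\Phi(w)=t$ therefore has a unique holomorphic
solution $w(t)$ near $t=0$ with $w(0)=\one$.

\begin{definition}[Tree cumulants and the functional $\pE$]
Let
\[
\kappa(v_1,\dots,v_k)=p\,\partial_{t_{v_2}}\cdots\partial_{t_{v_k}}
w_{v_1}\big|_{t=0}.
\]
This is symmetric in its arguments, because the Jacobian of $w(t)$ is symmetric.
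We have $\kappa(v)=p$, and the matrix $(\kappa(u,v))$ is $C:=pJ^{-1}$. For
$S\subseteq V$ define
\begin{equation}\label{eq:pE}
\pE[x_S]=2^{-|S|}\cdot\one[S\text{ is independent}]\cdot
\sum_{\pi\text{ partition of }S}\ \prod_{B\in\pi}\kappa(B),
\end{equation}
and extend $\pE$ to all polynomials by linearity and the rule $x_v^2=x_v$.
\end{definition}

\subsection{Properties other than PSDness}

By definition $\pE[1]=1$, the independent set axioms hold, and $\pE[x_v]=p/2$.
At $p=p_0$ this is the value claimed in Theorem~\ref{thm:det}, so only
positivity remains. We record two properties for its proof.

Call a tensor \emph{tame} if it is holomorphic in $p\in\Omega$ and its norm
$\|\cdot\|_*$ is at most a constant throughout $\Omega$. For functions of $p$,
write $f\equiv_rf'$ if $f-f'$ vanishes to order at least $r$ at $p=0$.

\begin{lemma}[Tree cumulants are bounded]\label{lem:kappa}
For each $k$, the tensor $\kappa(v_1,\dots,v_k)$ is tame.
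\end{lemma}

\begin{proof}
The case $k=1$ is clear. We show by induction on $j\ge1$ that the tensor
$\partial^jw(0)$, which has $j+1$ indices, is tame. For $j=1$ it is $J^{-1}$.
For $j\ge2$, differentiating $\Phi(w(t))=t$ exactly $j$ times gives
\[
\partial^jw=-J^{-1}\sum_{\pi}\Phi^{(|\pi|)}\big[\partial^Bw:\ B\in\pi\big],
\]
where $\pi$ runs over partitions of the $j$ derivatives into at least two
blocks. The derivative tensors of $\Phi$ at $\one$ are tame by
Lemma~\ref{lem:tensor}(iii). Each term is obtained from one of them by
contracting with tame tensors, one index at a time, so
Lemma~\ref{lem:tensor}(ii) applies.
\end{proof}

\begin{lemma}[Local agreement with a forest]\label{lem:local}
\leavevmode
\begin{enumerate}
\item[(i)] If $G$ is a forest and $p\in(0,p_0]$, then $\kappa$ gives the
cumulants of $y$, and $\pE$ is the expectation over $x$ in the forest process.
\item[(ii)] Let $F$ be an induced subgraph of $G$ containing every vertex within
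distance $r$ of a set $U$. For $v_1,\dots,v_k\in U$ we have
$\kappa^G(v_1,\dots,v_k)\equiv_r\kappa^F(v_1,\dots,v_k)$. Consequently
$\pE^G[x_S]\equiv_r\pE^F[x_S]$ for all $S\subseteq U$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By~\eqref{eq:h}, for small real $t$ the law $\mu_{pw(t)}$ is $\mu_{p\one}$
tilted by $e^{\langle t,y\rangle}$. Its mean $pw(t)$ is therefore the gradient
of $\log\E e^{\langle t,y\rangle}$, which identifies $\kappa$. Now
\eqref{eq:pE} is the moment--cumulant formula for $\E[x_S]=2^{-|S|}\E[y_S]$.

(ii) Expand~\eqref{eq:fixed} in powers of $p$. The constant term of $w_v(t)$ is
$e^{t_v}$. Its coefficient of $p^j$ is determined by $t_v$ and the coefficients
of lower powers at $v$ and its neighbors. By induction, this coefficient depends
only on the subgraph induced on the ball of radius $j$ about $v$, and on the
values of $t$ there.
\end{proof}

\section{PSDness analysis}\label{sec:psd}

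\subsection{The moment matrix in the Wick basis}

Let $\Lambda(t)=\log\pE[e^{\langle t,x\rangle}]$, a formal power series. Its
derivatives at $0$ are the cumulants $\tilde\kappa(v_1,\dots,v_k)$ of $\pE$. The
\emph{Wick polynomial} of $S\subseteq V$ is
\[
\phi_S=\Big(\prod_{v\in S}\partial_{t_v}\Big)
e^{\langle t,x\rangle-\Lambda(t)}\Big|_{t=0}.
\]
It equals $x_S$ plus a combination of the $x_{S'}$ with $S'\subsetneq S$, whose
coefficients are polynomials in the moments $\pE[x_U]$, $U\subseteq S$. Also
$\pE[\phi_S]=0$ for $S\ne\emptyset$. Under a true distribution, $\phi_S$ factors
over independent groups of variables, because $\Lambda$ is additive.

Let $M(S,T)=\pE[\phi_S\phi_T]$, where $S$ and $T$ range over independent sets of
size at most $D$. These $\phi_S$ span the polynomials of degree at most $D$
modulo the axioms. So it suffices to prove that $M\succeq0$ at $p=p_0$.
Differentiating $e^{\Lambda(s+t)-\Lambda(s)-\Lambda(t)}$ gives
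\begin{equation}\label{eq:wick}
M(S,T)=\sum_\pi\prod_{B\in\pi}\tilde\kappa(B),
\end{equation}
where $\pi$ runs over partitions of the disjoint union $S\sqcup T$ in which
every block meets both $S$ and $T$.

\subsection{Main lemmas and proof of the theorem}

\begin{definition}[Clusters]
Let $R\ge1$ and $R'\ge2R$. A \emph{cluster} is a nonempty independent set of at
most $D$ vertices with pairwise distances at most $R$. An independent set of at
most $D$ vertices is \emph{$(R,R')$-separated} if none of its pairwise distances
lies in $(R,R']$. Such a set splits uniquely into clusters at mutual distance
greater than $R'$.
\end{definition}

For a vector $z$ indexed by sets, let $z_k$ be its restriction to sets of size
$k$. Put $\gamma=(p_0/8)^D$.

\begin{lemma}[The moment matrix is bounded]\label{lem:bounded}
The matrix $M$ is holomorphic in $p$, and $\|M\|\le K$ on $\Omega$ for a
constant $K$.
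\end{lemma}

\begin{lemma}[Positivity on separated sets]\label{lem:separated}
For every $R\ge1$ and $\eta>0$ there is $R'\ge2R$, independent of $G$, such that
the following holds at $p=p_0$ when $G$ has girth greater than $2R'$. If
$k\le D$ and $z$ is a real vector supported on $(R,R')$-separated sets of size
at most $k$, then
\[
z^{\mathsf T}Mz\ \ge\ \gamma\|z_k\|^2-\eta\|z\|^2 .
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
Take $p=p_0$. We first remove the separation hypothesis. Fix $\eta\in(0,1)$ and
an integer $N\ge D^2/\eta^2$. Let $R_1=1$, and let $R_{i+1}$ be the $R'$ that
Lemma~\ref{lem:separated} gives for $R_i$ and $\eta$. Suppose the girth exceeds
$2R_{N+1}$, and let $z$ be supported on sets of size at most $k$.

A set has at most $D^2$ pairwise distances, so it fails to be
$(R_i,R_{i+1})$-separated for at most $D^2$ indices $i\le N$. By averaging, for
some $i$ the restriction $z'$ of $z$ to $(R_i,R_{i+1})$-separated sets satisfies
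$\|z-z'\|\le\eta\|z\|$. The two lemmas give
\begin{equation}\label{eq:top}
z^{\mathsf T}Mz\ \ge\ z'^{\mathsf T}Mz'-2K\eta\|z\|^2
\ \ge\ \gamma\|z_k\|^2-(2K+2)\eta\|z\|^2 .
\end{equation}

Now suppose the theorem fails. Then there is a sequence of graphs with girth
tending to infinity, and unit vectors $z$ with $z^{\mathsf T}Mz<0$. Pass to a
subsequence along which $\|z_k\|\to\alpha_k$ for each $k\le D$, and let $k$ be
the largest index with $\alpha_k>0$. By Lemma~\ref{lem:bounded}, deleting the
parts $z_j$ with $j>k$ changes $z^{\mathsf T}Mz$ by $o(1)$. Since
\eqref{eq:top} eventually holds for each $\eta$, we get
$\liminf z^{\mathsf T}Mz\ge\gamma\alpha_k^2>0$, a contradiction.
\end{proof}

\subsection{Bounding the moment matrix}

\begin{proof}[Proof of Lemma~\ref{lem:bounded}]
We first show that $\tilde\kappa$ is tame. For a partition $\sigma$ of $[k]$,
let $L_\sigma$ be the set of least elements of its blocks. By~\eqref{eq:pE}, for
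arbitrary vertices $v_1,\dots,v_k$,
\[
\pE[x_{v_1}\cdots x_{v_k}]=\sum_{\sigma}\
\prod_{B\in\sigma}\one[v_i\text{ is the same for all }i\in B]
\prod_{\substack{i,j\in L_\sigma\\ i<j}}\big(1-(I+A)_{v_iv_j}\big)
\sum_{\pi}\prod_{B\in\pi}\frac{\kappa(v_i:i\in B)}{2^{|B|}},
\]
where $\pi$ runs over partitions of $L_\sigma$. Indeed, only the $\sigma$ that
records which $v_i$ coincide can contribute.

Expand the middle product. The terms are indexed by \emph{diagrams}, each
consisting of $\sigma$, a graph on $L_\sigma$, and $\pi$. The term of a diagram
is a product of tame tensors: equality indicators, copies of $-(I+A)$, and
scaled copies of $\kappa$. Regard the index sets of these factors as the edges
of a hypergraph on $[k]$, and call the diagram connected if this hypergraph is.
To choose a diagram is to choose a partition of $[k]$ and a connected diagram on
each block, and the term is the product of the terms of the blocks. This is the
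relation that determines cumulants from moments. Hence
$\tilde\kappa(v_1,\dots,v_k)$ is the sum of the terms of the connected diagrams.
The factors of a connected diagram can be ordered so that each one after the
first shares an index with an earlier one. By Lemma~\ref{lem:tensor}(i),
$\tilde\kappa$ is tame.

Now fix $|S|$ and $|T|$, and let $S,T$ range over all tuples of these lengths.
Each term of~\eqref{eq:wick} is then a Kronecker product of flattenings of
$\tilde\kappa$, up to permuting rows and columns, because every block contains
both a row index and a column index. So each of the $(D+1)^2$ blocks of $M$ is a
submatrix of a sum of constantly many matrices of constant norm.
\end{proof}

\subsection{A single cluster}

Fix $R$, and assume the girth exceeds $4R+1$, so that balls of radius at most
$2R$ induce trees. For each cluster $S$, let $H_S$ be the ball of radius $R$
about a chosen vertex of $S$. Let $f_S$ be the Wick polynomial of $S$ for the
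forest process on $H_S$. It is also the Wick polynomial of $S$ on any induced
forest containing $H_S$. Write
\[
f_S=\sum_{v\in H_S}a_S(v)(y_v-p)+\psi_S,
\]
where the sum is the orthogonal projection of $f_S$ onto the span of the
$y_v-p$, $v\in H_S$. Extend $a_S$ by zero to $V$. For clusters $S,T$ define
\begin{equation}\label{eq:Sigma}
\Sigma(S,T)=a_S^{\mathsf T}\,C\,a_T
+\one[H_S\cap H_T\ne\emptyset]\cdot\E[\psi_S\psi_T].
\end{equation}
Here $C=pJ^{-1}$ is computed in $G$, and the expectation is taken on the tree
$H_S\cup H_T$.

\begin{claim}\label{cl:Sigma}
The matrix $\Sigma$ extends holomorphically to $\Omega$, with norm bounded in
terms of $R$ and constants only. If $F$ is an induced forest containing every
vertex within distance $r$ of $H_S\cup H_T$, then
$\Sigma(S,T)\equiv_r\E_F[f_Sf_T]$.
\end{claim}

\begin{proof}
On $H_S$ the covariance matrix of $y$ is $pJ_{H_S}^{-1}$, by
Lemma~\ref{lem:local}(i). Also $\E[(y_v-p)f_S]=p\,\E[f_S\mid y_v=1]$. Thus
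$a_S=J_{H_S}\,(\E[f_S\mid y_v=1])_{v\in H_S}$. It follows that $a_S(v)$ and
$\E[\psi_S\psi_T]$ are polynomials in $p$, $(1-p)^{-1}$ and $(1-2p)^{-1}$, taken
from a finite list that does not depend on $G$. The matrix $(a_S(v))$ and the
second term of~\eqref{eq:Sigma} have boundedly many nonzero entries in each row
and column. Together with $\|C\|\le4$, this proves the first assertion.

For $v\in H_S$, the variable $\psi_S$ is orthogonal to $1$ and $y_v$. As $y_v$
is binary, $\E[\psi_S\mid y_v]=0$. By the Markov property, $\psi_S$ is therefore
orthogonal to every $y_u$ with $u\in F$, and to $\psi_T$ when
$H_S\cap H_T=\emptyset$. So $\E_F[f_Sf_T]$ is given by~\eqref{eq:Sigma} with
$C^F$ in place of $C$. Now apply Lemma~\ref{lem:local}(ii).
\end{proof}

\begin{claim}\label{cl:gram}
Let $p=p_0$. There is a Euclidean space
$\cH=\cH_\emptyset\oplus\bigoplus_{U\text{ cluster}}\cH_U$ with vectors
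$\beta_S\in\cH$ such that $\Sigma(S,T)=\langle\beta_S,\beta_T\rangle$. The
component of $\beta_S$ in $\cH_U$ vanishes unless $U\subseteq S$, and its
component in $\cH_S$ has squared norm at least $(p/8)^{|S|}$.
\end{claim}

\begin{proof}
For a subtree $H$, let $\mathcal L_H$ be the space of functions of
$(y_v)_{v\in H}$. If $|H|\ge2$, let $W_H$ be the orthogonal complement in
$\mathcal L_H$ of the sum of the spaces $\mathcal L_{H'}$ over proper subtrees
$H'$ of $H$. Suppose $H$ and $H'$ are subtrees of a common tree with
$H\not\subseteq H'$. By the Markov property, conditioning on $(y_v)_{v\in H}$
maps $\mathcal L_{H'}$ into $\mathcal L_{H\cap H'}$, or into
$\mathcal L_{\{v\}}$ for one vertex $v\in H$ if $H\cap H'=\emptyset$. Hence
$W_H\perp\mathcal L_{H'}$. So the spaces $W_H$ are orthogonal to one another and
to all functions of a single $y_v$. By induction on size, $\mathcal L_{H_S}$ is
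spanned by such functions and the $W_H$ with $H\subseteq H_S$.

Expand $\psi_S$ in the characters $\xi_U=\prod_{v\in U}\xi_v$. The coefficient
of $\xi_\emptyset$ is orthogonal to all functions of a single $y_v$. Therefore
\[
\psi_S=\sum_{H\subseteq H_S,\ |H|\ge2}\psi_{S,H}
+\sum_{\emptyset\ne U\subseteq S}\xi_U\,f_{S,U}(y),\qquad\psi_{S,H}\in W_H,
\]
where $f_{S,U}$ is the coefficient of $\xi_U$ in $f_S$. By orthogonality,
\[
\Sigma(S,T)=a_S^{\mathsf T}Ca_T
+\sum_{H\subseteq H_S\cap H_T}\E[\psi_{S,H}\psi_{T,H}]
+\sum_{\emptyset\ne U\subseteq S\cap T}\E[f_{S,U}f_{T,U}].
\]
The first term is a Gram matrix because $C\succeq0$. The term of a fixed $H$ or
$U$ is also a Gram matrix, since all the variables in it live on one tree, a
ball of radius $2R$. Let $\cH_\emptyset$ hold the vectors for the first term and
the terms indexed by $H$, and let $\cH_U$ hold the $f_{S,U}$.

Finally $f_{S,S}=2^{-|S|}y_S$, so it remains to show that
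$\E[y_S]\ge(p/2)^{|S|}$. Reveal $y$ from a root down, requiring $y=0$ on the
parents of vertices of $S$ and $y=1$ on $S$. Given the earlier requirements,
each of the first kind holds with probability at least $1/2$, and each of the
second kind with probability at least $p$.
\end{proof}

\subsection{Several clusters}

\begin{proof}[Proof of Lemma~\ref{lem:separated}]
Let $r$ be a large integer, chosen below. Put $\rho=r+R$ and $R'=2D(2\rho+1)$.
Restrict $M$ to $(R,R')$-separated sets. If $S$ has clusters $S_1,\dots,S_j$ and
$T$ has clusters $T_1,\dots,T_l$, define
\[
P(S,T)=\one[j=l]\sum_{\tau}\prod_{i=1}^j\Sigma(S_i,T_{\tau(i)}),
\]
where $\tau$ runs over permutations of $[j]$. We show that $P$ satisfies the
required inequality and that $M$ is close to $P$.

\paragraph{The matrix $P$ is positive.}
At $p=p_0$, the matrix $P$ is the Gram matrix of the vectors
\[
\hat\beta_S=\frac1{\sqrt{j!}}\sum_\tau
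\beta_{S_{\tau(1)}}\otimes\dots\otimes\beta_{S_{\tau(j)}}
\ \in\ \bigoplus_{i\le D}\cH^{\otimes i}.
\]
Let $U$ be a separated set of size $k$, with clusters $U_1,\dots,U_j$ in some
order. Consider the component of $\sum_Sz(S)\hat\beta_S$ in
$\cH_{U_1}\otimes\dots\otimes\cH_{U_j}$. By Claim~\ref{cl:gram}, only sets
$S\supseteq U$ contribute to it. Since $|S|\le k$, only $S=U$ does, and through
a single $\tau$. The component therefore has squared norm at least
$\gamma z(U)^2/j!$. These subspaces are mutually orthogonal, so summing over all
$U$ and all orders gives
\begin{equation}\label{eq:Ppos}
z^{\mathsf T}Pz\ge\gamma\|z_k\|^2 .
\end{equation}

\paragraph{The matrices $M$ and $P$ agree to order $r$.}
Fix separated sets $S$ and $T$. Let $F$ be induced by the vertices within
distance $\rho$ of $S\cup T$. It is covered by at most $2D$ balls of radius
$\rho$, and a shortest path in $F$ has at most $2\rho+1$ vertices in each ball.
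So every component of $F$ has diameter less than $R'$. Since the girth exceeds
$2R'$, the graph $F$ is a forest. Each cluster lies in one component, and no
component contains two clusters of $S$ or two clusters of $T$.

The components are independent under the forest process, so the Wick polynomial
of $S$ on $F$ is $\prod_if_{S_i}$, and likewise for $T$. Hence
\[
M(S,T)\ \equiv_r\ \E_F\Big[\prod_{i\le j}f_{S_i}\prod_{i\le l}f_{T_i}\Big]
\ =\ \one[j=l]\sum_\tau\prod_{i\le j}\E_F[f_{S_i}f_{T_{\tau(i)}}]
\ \equiv_r\ P(S,T).
\]
The first step is Lemma~\ref{lem:local} and the last is Claim~\ref{cl:Sigma}.
For the middle step, recall that each $f_{S_i}$ and $f_{T_i}$ has mean zero. If
some component contains exactly one of these clusters, both sides vanish.
Otherwise the components match the clusters of $S$ with those of $T$, and both
sides equal the term of that matching.

\paragraph{The matrices $M$ and $P$ are close in norm.}
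The block of $P$ on sets with $j$ clusters is a submatrix of a sum of $j!$
copies of $\Sigma^{\otimes j}$ with permuted columns. By Claim~\ref{cl:Sigma}
and Lemma~\ref{lem:bounded}, $M-P$ is holomorphic on $\Omega$ with norm at most
some $K_R$, which depends on neither $r$ nor $G$. Let $\zeta$ be a conformal map
from $\Omega$ onto the unit disc with $\zeta(0)=0$. For a fixed real vector $z$,
the function $p\mapsto z^{\mathsf T}(M-P)z$ is bounded by $K_R\|z\|^2$ and
vanishes to order at least $r$ at $0$. By the Schwarz lemma, at $p=p_0$,
\[
|z^{\mathsf T}(M-P)z|\ \le\ K_R\,|\zeta(p_0)|^r\,\|z\|^2 .
\]
The number $|\zeta(p_0)|$ is a constant less than $1$. Choose $r$ with
$K_R|\zeta(p_0)|^r\le\eta$ and combine with~\eqref{eq:Ppos}.
\end{proof}

\end{document}
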